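# The classification of (1,1) knots in lens spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ye classified a five-parameter family of $(1,1)$ knots, the constrained knots. We classify all $(1,1)$ knots in all lens spaces: two non-isomorphic $(1,1)$ diagrams define the same knot exactly when they differ by a single application of one of three explicit moves. We deduce that a knot has at most three $(1,1)$ diagrams, and we show that this bound is attained. We also prove Ye's conjecture on the hyperbolicity of constrained knots.

## 1. Introduction

A **$(1,1)$ diagram** $(T^2,\alpha,\beta,z,w)$ consists of an oriented torus, two basepoints, and two nonseparating curves taken up to isotopy in $T^2-\{z,w\}$. We abbreviate it to $(\alpha,\beta)$. Let $\sigma$ and $\tau$ be the slopes of $\alpha$ and $\beta$ on $T^2$. We assume $\sigma\ne\tau$, so the diagram defines a knot in an oriented lens space, possibly $S^3$.

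Knots are **equivalent** if an orientation-preserving diffeomorphism carries one to the other. An **isomorphism** of diagrams is a diffeomorphism of tori matching the sets of basepoints. It must either preserve orientation and send $(\alpha,\beta)$ to $(\alpha',\beta')$, or reverse orientation and send $(\alpha,\beta)$ to $(\beta',\alpha')$. A diagram is **simple** if $\alpha$ and $\beta$ can be made to cross always with the same sign.

A **constrained knot** $C(p,q,l,u,v)$ has a diagram in which $\beta$ misses a curve $\beta_0$ with $(\alpha,\beta_0)$ simple. For $2\le l\le p$ and $u>2v>0$, Ye [17, Theorem 1.2] proved that the only coincidences among these knots are
$$C(p,q,l,u,v)\cong C(p,q',l,u,v),\qquad qq'\equiv1\pmod p,\quad l\in\{2,p\}.$$
He noted that no explicit classification of general $(1,1)$ knots was known. We give one.

For a slope $\lambda$ and an arc $a$ from $z$ to $w$, let $\lambda_a$ be the unique curve of slope $\lambda$ missing $a$. Consider the following moves.

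1. **Flip.** Suppose $(\alpha,\beta)=(\sigma_a,\tau_b)$ and a nonseparating curve $\ell$ misses $a\cup b$. Let $\rho$ be the reflection of the annulus $T^2-\ell$ in a core circle through $z$ and $w$. The new diagram is $(\sigma_{\rho(b)},\tau_{\rho(a)})$.
2. **Exchange.** Suppose an arc $e$ from $z$ to $w$ crosses $\alpha$ once, and $\beta$ is disjoint from, but not isotopic to, $\tau_e$. Let $\phi$ be a diffeomorphism of $T^2$ that is the reflection in $e$ near $e$ and sends $\sigma_e$ to $\tau_e$. The new diagram is $(\phi^{-1}(\beta),\phi(\alpha))$.
3. **Inversion.** Replace the standard diagram of $C(p,q,1,u,v)$, with $u>1$, by that of $C(p,q,1,u,v')$, where $vv'\equiv1\pmod u$.

Up to isomorphism, the results do not depend on the choices of $\rho$ and $\phi$.

**Theorem 1.1.** *Two $(1,1)$ diagrams define equivalent knots if and only if, up to isomorphism, they are equal or differ by one flip, one exchange or one inversion.*

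The standard diagrams of $C(p,q,l,u,v)$ with $l\in\{2,p\}$ admit an exchange, which explains the exceptional case of Ye's theorem. In $S^3$ one can take $\phi$ to be an involution, and the exchange does nothing. In other lens spaces the moves interact, and a knot can have more than two diagrams.

**Theorem 1.2.** *A knot in a lens space has at most three $(1,1)$ diagrams up to isomorphism. For all $m>n\ge2$, infinitely many knots in $L(mn-1,n)$ have exactly three.*

We also prove [17, Conjecture 1.12].

**Theorem 1.3.** *The knot $C(p,q,l,u,v)$ is hyperbolic whenever $2\le l\le p$ and $v\not\equiv\pm1\pmod u$.*

The $(1,1)$ decompositions of torus knots were determined by Morimoto [13], and those of 2-bridge knots by Kobayashi and Saeki [11]. Tomova [16] proved uniqueness for bridge surfaces of large distance. Chang and Yang [3] recover diagrams from the associated presentations of knot groups. The closest general result is due to Hayashi [9]. He gave necessary conditions for a knot to have two non-isotopic splitting tori, one alternative being that the tori share a twice-holed torus.

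Our strategy follows the comparison of genus two Heegaard splittings by Rubinstein and Scharlemann [14], corrected in [1]. The flip is the analogue of their cabling construction, and a case of it appears in [5]. We track level curves in the manner of Hatcher and Thurston [7]. The flat model behind Theorem 1.2 is related to the paths of Frías [4] and the trees of Kent, Leininger and Schleimer [10].

*Organization.* Section 2 collects conventions and standard lemmas. Section 3 shows that the moves preserve knots. Section 4 compares two splitting tori that meet in a good position. Section 5 finds such a position and proves Theorem 1.1. The last two sections prove Theorems 1.2 and 1.3.

## 2. Preliminaries

Let $K$ be a knot in a lens space $Y$, and let $p=|H_1(Y;\mathbb Z)|$. A meridian of $K$ has infinite order in $H_1(Y-K;\mathbb Z)$. Surfaces meet $K$ transversely, in **punctures**, and curves avoid the punctures. Annuli are unpunctured unless stated otherwise. Isotopies preserve $K$, and $K$ is vertical in any region called a product. We do not distinguish a complement from its closure.

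A **c-disk** is a disk with at most one puncture. A curve in a surface is **inessential** if it bounds a c-disk there, and **trivial** if that disk is unpunctured. An arc is **essential** if it does not cut off an unpunctured disk. A **trivial ball** meets $K$ in the empty set or in an unknotted arc.

An essential curve in a twice-punctured torus is **long** if it is nonseparating, and **round** otherwise. Round curves bound neighborhoods of arcs from $z$ to $w$. Disjoint essential curves form at most two parallel families, and at most one family is round. Two disjoint nonparallel essential curves form a **pants decomposition**.

We use two standard properties of rational tangles.

- **(R1)** An orientation-preserving involution of the boundary sphere that permutes the four punctures and fixes none of them extends over the tangle.
- **(R2)** A properly embedded twice-punctured disk is boundary parallel, unless its boundary is null-homotopic in the complement of the strings.

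The lemmas in this section are essentially known; compare [8, 9]. We include proofs in the forms we need.

### 2.1. Surfaces in a solid torus

Let $t$ be a trivial arc with ends $z,w$ in a solid torus $V$. A **shadow** is an arc in $\partial V$ that cobounds a cancelling disk with $t$. Let $E$ be a meridian disk missing some cancelling disk, and put $\alpha=\partial E$. A **disk curve** is an essential curve in $\partial V$ that bounds a c-disk in $V$. Every sphere in $V$ with at most two punctures bounds a trivial ball.

**Lemma 2.1.**

*(i) An essential curve is a disk curve if and only if it can be isotoped off $\alpha$. Such a curve bounds an unpunctured disk if and only if it is round or isotopic to $\alpha$.*

*(ii) Let $F\subset V$ be properly embedded, with $F-t$ incompressible in $V-t$. Suppose $\partial F$ is essential and cannot be isotoped off $\alpha$. Then $F$ has an unpunctured $\partial$-compressing disk that meets both $F$ and $\partial V-\partial F$ in essential arcs.*

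*Proof.* For (ii), put $\partial F$ and $\alpha$ in minimal position and remove the closed curves of $F\cap E$. Suppose an arc of $F\cap E$ cuts an unpunctured disk off $F$. An outermost such disk meets $\partial V$ in an arc with both ends on one side of $\alpha$. That arc cuts a disk off $\partial V-\alpha$. This disk contains a basepoint by minimality, and hence contains both, since $t$ joins them.

Counting endpoints gives an arc of $\partial F$ with both ends on the other side of $\alpha$. It cuts off a disk without basepoints, a contradiction. So all arcs of $F\cap E$ are essential in $F$, and an outermost disk of $E$ proves (ii).

A c-disk has no essential arc, so (ii) shows that disk curves miss $\alpha$. Conversely, cutting along $E$ gives a trivial ball. Any curve on its boundary bounds a c-disk, which is punctured exactly when the curve separates $z$ from $w$. ∎

Thus the shadows are the arcs from $z$ to $w$ that miss $\alpha$ up to isotopy. The long disk curves other than $\alpha$ are called **cut curves**.

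**Lemma 2.2.** *Let $C\subset V-t$ be a properly embedded incompressible annulus with essential boundary. Then $\partial C$ bounds an annulus $N\subset\partial V$, and $C\cup N$ bounds a solid torus $U\subset V-t$. If $N$ winds once around $U$, then $C$ is parallel to $N$. Otherwise $N$ is long and winds at least twice, $t$ has a cancelling disk missing $U$, and $V-U$ is a solid torus on which $C$ is longitudinal.*

*Proof.* If $\partial C$ misses $\alpha$, it consists of two parallel cut curves. Then $C$ can be moved off $E$, and it is parallel to $N$ in the resulting trivial ball.

Otherwise $\partial$-compress $C$ to a disk $D\subset V-t$. Since $\partial D$ misses $\partial C$, it is not $\alpha$. If it is trivial, then $C$ is boundary parallel. If not, it is round, and $D$ cuts off a trivial ball containing $t$. The annulus $C$ is the frontier of the union of this ball with a neighborhood of an arc in $\partial V$. That union is $V-U$. ∎

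In the second case of the lemma we call $C$ **cabled**. The solid tori cut off by two disjoint cabled annuli are nested, because a longitude of $V-U$ is not a proper power.

**Lemma 2.3.** *A longitude of $V$ that crosses some shadow at most once meets $\alpha$ once. If two disjoint nonparallel long curves each meet $\alpha$ once, then $V=G\times I$ for a once-punctured annulus $G$, and the curves are the cores of $\partial G\times I$.*

*Proof.* The first statement is a count in the once-holed torus complementary to the shadow. For the second, $\alpha$ crosses each of the two complementary punctured annuli in one spanning arc. Cutting along $E$ gives a trivial ball, which is a product between the two resulting punctured disks. Now reglue along $E$. ∎

### 2.2. Splitting tori

A **splitting torus** $P$ divides $Y$ into solid tori $A$ and $B$, each meeting $K$ in a trivial arc. It determines a diagram $(\alpha,\beta)$. Two splitting tori are **equivalent** if an orientation-preserving diffeomorphism of $(Y,K)$ carries one to the other. This happens exactly when their diagrams are isomorphic.

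We call $P$ **weakly reducible** if a disk curve of $A$ misses a disk curve of $B$, and **strongly irreducible** otherwise. If $\alpha$ meets a disk curve $\gamma$ of $B$ once, then the round curve $\partial N(\alpha\cup\gamma)$ shows that $P$ is weakly reducible.

A **flip curve** is a long curve missing a shadow of $A$ and a shadow of $B$. Its winding numbers around $A$ and $B$ are denoted by $n_A$ and $n_B$.

Suppose a curve of $S\cap P$ is inessential in $P$ and bounds a c-disk in the surface $S$ with interior off $P$. An isotopy of $P$ across a trivial ball removes it, and removes no curve essential in $P$. We use this without further comment.

**Lemma 2.4.** *Let $D$ be a c-disk transverse to $P$, with boundary in $P$ or disjoint from $P$. If some curve of $D\cap P$ is essential in $P$, then one such curve is a disk curve. Its disk is unpunctured if $D$ is.*

*Proof.* Take such a curve innermost in $D$, and remove the curves inside it. ∎

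**Lemma 2.5.** *If $K$ has a simple diagram, then all its diagrams are isomorphic. If the exterior of $K$ is a solid torus, then its diagram is simple, and some arc from $z$ to $w$ crosses $\alpha\cup\beta$ exactly once.*

*Proof.* In minimal position $|\alpha\cap\beta|=\operatorname{rk}\widehat{HFK}(Y,K)$; see [6]. So all diagrams of $K$ are simple if one is. The Heegaard torus of $Y$ is unique up to isotopy [2], and the $p$ positions of $w$ relative to $z$ in a simple diagram give distinct homology classes. This proves the first statement. A core of a Heegaard solid torus has a simple diagram with basepoints in adjacent regions, which gives the second. ∎

**Lemma 2.6.** *The diagram of a weakly reducible splitting torus is simple, or is the standard diagram of some $C(p,q,1,u,v)$ with $u>1$.*

*Proof.* Disjoint long curves have equal slopes. So one of the two disjoint disk curves is round, say $\partial N(a)$ for a shadow $a$ of $A$. If $\beta$ misses $a$, the diagram is simple. Otherwise the second disk curve is the cut curve $\beta_0=\tau_a$. Then $(\alpha,\beta_0)$ is simple with both basepoints in one region, and $\beta$ misses $\beta_0$. This is the case $l=1$ of [17, Section 3]. ∎

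A **sweep-out** for $P$ is a function $f:Y\to[0,1]$ whose interior levels are copies of $P$ and whose extreme levels are cores of $A$ and $B$, each touching $K$ once.

**Lemma 2.7.** *Suppose $P$ is strongly irreducible. Then every sphere in $Y$ with at most two punctures bounds a trivial ball. If $Y-K$ contains an essential torus, then $P$ has a flip curve with $n_A,n_B\ge2$.*

*Proof.* Put the sphere or torus $S$ in general position with respect to a sweep-out. It meets levels near $0$ in copies of $\alpha$, and levels near $1$ in copies of $\beta$. The curves in consecutive regular levels can be made disjoint. Hence some level meets $S$ in no disk curve. By Lemma 2.4, we can remove all curves in that level that are inessential in $S$. A sphere is then disjoint from $P$, which proves the first statement.

Let $S$ be the torus, and suppose a remaining curve is inessential in $P$. An innermost one bounds a punctured disk, and surgery turns $S$ into the boundary of a trivial ball. Then $S$ is compressible or boundary parallel, a contradiction. So Lemma 2.2 applies to the annuli of $S-P$. Remove those parallel into $P$. Some annuli remain, since a handlebody contains no incompressible torus. Any remaining curve is adjacent to cabled annuli on both sides. ∎

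## 3. Moves on diagrams

Let $e$ be an arc such that $\sigma_e$ and $\tau_e$ are cut curves of $A$ and $B$. Put $D=N(e)$ and $F=P-D$. A neighborhood of $F$ and the two punctured disks is a two-string tangle $\mathcal T$ in a punctured lens space. It depends only on $(T^2,e,\sigma,\tau)$. Its complement is a ball, which $D$ divides into rational tangles $\mathcal R_\alpha\subset A$ and $\mathcal R_\beta\subset B$. Thus
$$(Y,K)=\mathcal T\cup\mathcal R_\alpha\cup\mathcal R_\beta.\tag{1}$$

**Proposition 3.1.** *Each move preserves the equivalence class of the knot.*

*Proof.* For a flip, push $K$ along cancelling disks into the solid torus $(T^2-N(\ell))\times[-1,1]$. The map $(x,s)\mapsto(\rho(x),-s)$ rotates this solid torus about its core, so it is realized by an ambient isotopy of $Y$. It produces the knot of the flipped diagram.

For an exchange, both diagrams have a decomposition (1), with the same $\mathcal T$. The maps $\phi$ and $\phi^{-1}$ identify $\mathcal R_\alpha$ and $\mathcal R_\beta$ with the new tangles in $B$ and $A$ respectively. They agree on $D$. So the new knot is obtained by regluing $\mathcal R_\alpha\cup\mathcal R_\beta$ by an orientation-preserving involution that swaps the two halves of $\partial\mathcal T$. Since $e$ crosses $\alpha$ once, $\mathcal R_\alpha$ is a product $D\times I$. Hence $\mathcal R_\alpha\cup\mathcal R_\beta$ is rational, and (R1) gives an equivalence that is the identity on $\mathcal T$.

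Finally, $C(p,q,1,u,v)$ is the connected sum of the core knot $C(p,q,1,1,0)$ and the 2-bridge knot $\mathfrak b(u,v)$ [17, Section 7]. By Schubert [15], $\mathfrak b(u,v)\cong\mathfrak b(u',v')$ exactly when $u=u'$ and $v'\equiv v^{\pm1}\pmod u$. ∎

Let $\gamma$ be a cut curve of $B$. Surger $P$ along its punctured disk, and tube the resulting sphere along the arc $K\cap A$. Denote this torus by $P[\gamma]$. The definition for a cut curve of $A$ is symmetric.

We call $(P,\gamma)$ **special** if a shadow $e$ of $A$ crosses $\gamma$ once. In this case let $c$ be the long curve missing $e\cup\gamma$. It has slope $\tau$. Let $U\subset A-K$ be a solid torus carrying the core of $A$, missing the cancelling disk of $e$, and meeting $P$ in a neighborhood of $c$. Then $W=Y-U$ is a solid torus with meridian $c$.

**Lemma 3.2.** *If $(P,\gamma)$ is special, then $W=(\Delta\times I)\cup\mathcal R$, where $\Delta$ is a twice-punctured meridian disk and $\mathcal R$ is a rational tangle. Tubing $\partial\mathcal R$ along one or the other string of $\Delta\times I$ gives $P$ or $P[\gamma]$. These two tori are equivalent.*

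*Proof.* Lemma 2.3 applies to $c$ and $\gamma$ on $A-U$. So $A-U$, together with a neighborhood of the punctured disk bounded by $\gamma$, is a product $\Delta\times I$. The rest of $B$ is $\mathcal R$. The half-turn of $\Delta$ that swaps its punctures extends over $U$, by the circle action with orbit $c$. It extends over $\mathcal R$ by (R1), and it swaps the two tori. ∎

**Proposition 3.3.** *Let $\gamma$ be a cut curve of $B$ such that $P[\gamma]$ is a splitting torus. Then $(\alpha,\gamma)$ is simple, and the diagram of $P[\gamma]$ is isomorphic to $(\alpha,\beta)$ or to an exchange of it.*

*Proof.* One side of $P[\gamma]$ is $A-N(K)$ with a 2-handle attached along $\gamma$. This is the exterior of the knot with diagram $(\alpha,\gamma)$. By Lemma 2.5, that diagram is simple and some arc $e$ crosses $\alpha\cup\gamma$ once. If $e$ crosses $\gamma$, apply Lemma 3.2.

Otherwise $\gamma=\tau_e$, and an exchange is defined. After the exchange, the rational tangle in $B$ is a product. So the new splitting torus is isotopic to $F\cup(\partial\mathcal T\cap B)$. This is $\partial\mathcal T$ tubed along its string in $A$, which is $P[\gamma]$. ∎

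## 4. Good positions

Let $P$ and $Q$ be transverse splitting tori for $K$. Suppose every curve of $P\cap Q$ is essential in both tori and is a disk curve for neither. By Lemma 2.2, two such curves are parallel in $P$ exactly when they are parallel in $Q$. We say that $P$ and $Q$ are in **good position** if, in addition, some parallel family has odd size.

We call $Q$ **adjacent** to $P$ if one of the following holds:

- $Q$ is equivalent to $P$;
- its diagram is isomorphic to a flip of the diagram of $P$ with $n_An_B\ge2$;
- $Q$ is equivalent to $P[\gamma]$ for a cut curve $\gamma$ of $A$ or $B$.

**Proposition 4.1.** *Splitting tori in good position are adjacent to each other.*

For the rest of this section, replace $Q$ by an equivalent torus in good position with $|P\cap Q|$ minimal. The components of $P-Q$ and $Q-P$ are called **pieces**. The components of $Y-(P\cup Q)$ are called **regions**.

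**Lemma 4.2.** *Every annular piece is cabled, and $P\cap Q$ has one of the following types:*

- *(LL) two nonparallel long curves;*
- *(R) one round curve;*
- *(RLL) one round curve and two parallel long curves.*

*The type is the same in both tori.*

*Proof.* An annular piece of $Q$ cuts off a solid torus $U$ as in Lemma 2.2. Any piece inside $U$ is unpunctured and has its boundary in one family. It is not a once-holed torus, since that family is nonzero in $H_1(U)$. So it is an annulus. If the original piece were boundary parallel, pushing $U$ across $P$ would remove an even number of curves from one family and preserve good position. The same argument applies to pieces of $P$. Thus annular pieces are cabled, and a round family has size one.

Suppose a long family has at least three curves. Its annuli in $Q$ cut off nested solid tori on both sides of $P$. Let $\mathcal N$ be a neighborhood of these solid tori and of the annulus in $P$ containing the family. It is Seifert fibered over a disk. Its two exceptional fibers are the cores of the smallest solid torus on each side.

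Each of $P\cap\mathcal N$ and $Q\cap\mathcal N$ is one vertical annulus. The first separates the exceptional fibers. So does the second, since otherwise cabled annuli would cut two disjoint solid tori off one side of $Q$.

An arc separating two marked points in a disk is unique up to sliding its ends. So after a power of the boundary Dehn twist and an isotopy fixing the boundary, the two base arcs meet at most twice. The twist lifts to a diffeomorphism supported near $\partial\mathcal N$. The parity of the intersection is unchanged, so this contradicts minimality.

Hence every family has size at most two. In each torus the number of long curves is even, because $P\cap Q$ bounds. Together with the odd family, this gives the list. ∎

Consider a region bounded by one piece of each torus. We call it **almost a product** if it is a product between the two pieces, possibly after deleting a solid torus that misses $K$ and meets each piece in one long annulus. We call it a **tube** if one piece is a twice-punctured disk and the region is a neighborhood of this disk and an arc of $K$.

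**Lemma 4.3.** *In types (LL) and (R), each side of $P$ and each side of $Q$ contains a region that is almost a product or a tube. In type (RLL), the two disks cobound a product and the two pairs of pants cobound a region that is almost a product.*

*Proof.* By symmetry it suffices to consider the side $A$. The surface $Q\cap A$ is incompressible in $A-K$, since none of its boundary curves is a disk curve. Lemma 2.1 gives a $\partial$-compressing disk, meeting pieces $F\subset Q$ and $G\subset P$. Let $F'$ be the compressed surface, and let $G'$ be $G$ cut along the compressing arc.

Only in type (RLL) could we have $\partial F\ne\partial G$. Then one piece is a pair of pants and the other is an annulus or a twice-punctured disk. A component of $F'\cup G'$ would be a c-disk bounded by a curve of $P\cap Q$, which is impossible. Also $F$ and $G$ are not both annuli, as they would then be parallel.

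So $F'$ and $G'$ have the same boundary, and they consist of annuli and once-punctured disks. Suppose one of $F,G$ is a disk and the other is a once-holed torus. Then $F'\cup G'$ bounds a trivial ball, and the region is a tube.

In all other cases $F$ and $G$ are homeomorphic, and we claim that each component of $F'$ has the same boundary as a component of $G'$. In type (LL), the other pairing would give a c-disk bounded by a curve of $P\cap Q$. For two pairs of pants, it would give an annulus with nonparallel boundary curves, or two disjoint annuli with alternating boundaries. Both contradict Lemma 2.2. In the remaining cases there is only one pairing.

Thus the paired components bound trivial balls and solid tori. By Lemma 2.2 and nesting, all are products except at most one solid torus. Undoing the compression shows that the region is almost a product. ∎

**Lemma 4.4.** *Suppose a splitting torus $Q'$ is obtained from $P$ by replacing disjoint long annuli $N_1,N_2$ by annuli $C_1\subset A$ and $C_2\subset B$ with $\partial C_i=\partial N_i$, each cabled or boundary parallel. Then $Q'$ is adjacent to $P$.*

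*Proof.* Let $C_i\cup N_i$ bound $U_i$, and put $A^\circ=A-U_1$ and $B^\circ=B-U_2$. The sides of $Q'$ are $A^\circ\cup U_2$ and $B^\circ\cup U_1$. We may assume that $C_1$ is cabled. If $C_2$ is not, we may take $N_2$ parallel to $N_1$.

The annulus $N_1$ is incompressible in $B^\circ\cup U_1$, since a solid torus contains no punctured lens space. So it is cabled there. By Lemma 2.2, the core of $C_1$ is a longitude of $A^\circ$ missing a shadow, and the core of $N_1$ is a longitude of $B^\circ$ missing a shadow.

Suppose first that $N_1$ and $N_2$ are not parallel. Then $C_2$ is cabled, and the same statements hold for $N_2$ and $C_2$. By Lemma 2.3, both $A^\circ$ and $B^\circ$ are products $G\times I$, with $G$ a once-punctured annulus. The pure mapping class group of a thrice-punctured sphere is trivial, so $A^\circ\cup B^\circ=G\times S^1$. Rotation of $S^1$ through $\pi$ extends to an isotopy of $(Y,K)$ carrying $P$ to $Q'$.

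Now suppose that $N_1$ and $N_2$ are parallel. Then $P$ and $Q'$ share a twice-punctured annulus $G$ containing both shadows. Moreover $Y$ is Seifert fibered over $S^2$, with $P$, $Q'$ and $G$ vertical. All exceptional fibers are among the cores of $U_1$ and $U_2$, and we mark the images of these two cores.

Push $K$ along the cancelling disks into $G\times[-1,1]$, the preimage of a disk $\omega\subset S^2$. Outside $\omega$, the tori project to two arcs with the same ends, each separating the marked points. So there is an isotopy of $S^2$, fixing the marked points and rotating $\omega$ through a multiple of $\pi$, that carries one projection to the other. Its lift carries $Q'$ to $P$. It carries $K$ either to itself or to the knot of the flipped diagram. ∎

*Proof of Proposition 4.1.* In types (LL) and (R) there are four regions, arranged cyclically. By Lemma 4.3, any two consecutive regions include one that is almost a product or a tube. Hence two opposite regions both have this property.

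If they are tubes, then $Q=P[\gamma]$ for a cut curve $\gamma$. Otherwise both are almost products, and $Q$ is isotopic to a torus as in Lemma 4.4. The same holds in type (RLL), where one annulus is replaced on each side of $P$, or on one side only. Finally, good position is symmetric in $P$ and $Q$. ∎

## 5. Classification

In this section $Q$ is a strongly irreducible splitting torus and $P$ is any splitting torus for $K$. Let $\{c_1,c_2\}$ be a pants decomposition of $Q$. A transverse position of $P$ is **odd** for it if the curves of $P\cap Q$ essential in $Q$ are copies of $c_1$ and $c_2$, both occur, and one occurs an odd number of times. If both curves are long, both numbers are then odd.

**Lemma 5.1.** *One of the following holds.*

*(i) $P$ has an odd position for a pants decomposition containing no disk curve of $Q$.*

*(ii) $(Q,\gamma)$ is special for some $\gamma$, and $P$ has an odd position for $\{c,\gamma\}$, with $c$ as in Section 3.*

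*(iii) $K$ is a torus knot.*

*(iv) Two disk curves on opposite sides of $Q$ meet once.*

*Proof.* Let $f$ be a sweep-out for $P$, and let $Q_t$ be the levels of a sweep-out for $Q$. Call the punctures and the critical points of $f|Q_t$ singular. By [11] we may assume that this family of functions is generic. Apart from the extrema on the two cores, this means the following. For all but finitely many $t$, the function is Morse, with its singular points at distinct levels. At each remaining $t$ there is one birth or death, or two singular points pass through the same level.

Fix a generic $t$. Regular levels cut $Q_t$ into disks, annuli, pairs of pants and once-punctured annuli. By Euler characteristic, exactly two subsurfaces of the last two kinds have no trivial boundary curve. So the essential level curves form a pants decomposition $\mathcal P_t$.

We claim that $P$ has an odd position for $\mathcal P_t$. If both curves are long, each occurs once in the boundary of either of those two subsurfaces. Crossing its singular level changes the parity of both counts. Otherwise one subsurface is bounded by the round curve and two copies of the long curve. On one side of its saddle, the round curve occurs an odd number of times. If the long curve is absent there, push a thin annulus of $P$ through the subsurface to create two copies of it.

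Suppose (i) fails, so that every $\mathcal P_t$ contains a disk curve. For $t$ near $0$ or $1$, it contains the meridian of the corresponding side. So at some exceptional $t$ there are disk curves $d,d'$ of opposite sides, occurring just before and just after $t$. They cannot be made disjoint.

Hence two singular points lie on one component $\Gamma$ of a level set, and $d,d'$ lie in its neighborhood $N$. The graph $\Gamma$ has two vertices, each a saddle of valence four or a puncture of valence two. The curves $d$ and $d'$ need cross only along edges joining the two vertices, at most once on each.

If $N$ is not planar, then $\Gamma$ has four such edges $e_1,\dots,e_4$. The intermediate level curves follow $e_1e_2$ and $e_3e_4$ before $t$, and $e_2e_3$ and $e_4e_1$ after $t$. This gives (iv).

Otherwise $N$ is a sphere with four holes, counting punctures. No boundary curve is trivial in $Q$, since $d$ and $d'$ cannot be separated. So $N$ is isotopic to the complement of a long curve $c$, which belongs to both pants decompositions. Since $d\cdot d'=0$ and the two sides have different meridional slopes, one of the curves, say $d$, is round.

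If the minimal intersection number is four, then $d$ and $d'$ partition the holes in the same way. They then enclose shadows with disjoint interiors, which gives (iii). If it is two, then $d'$ is long and crosses the shadow inside $d$ once. It is a cut curve, since otherwise $c$ would be a disk curve on its side, disjoint from $d$. This gives (ii). ∎

**Lemma 5.2.** *In case (i), the tori can be put in good position.*

*Proof.* Suppose a copy of $c_i$ bounds a c-disk in $P$, $A$ or $B$. Push its interior off $P$. Lemma 2.4 gives a disk curve of $Q$ that can be made disjoint from $c_1\cup c_2$. It is parallel to $c_1$ or $c_2$, a contradiction.

So the curves inessential in $P$ are inessential in $Q$, and we remove them. Consider an annulus of $P-Q$ with one end a copy of $c_i$. Its other end is essential in $Q$, since $c_i$ is not a disk curve. By Lemma 2.2, it is again a copy of $c_i$. Thus the copies of $c_1$ and $c_2$ form two complete parallel families in $P$, and there are no other curves. ∎

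**Lemma 5.3.** *In case (ii), the tori are equivalent.*

*Proof.* Use the notation $c,U,W,\Delta,\mathcal R$ of Lemma 3.2 for $Q$. We have $p\ge2$, since otherwise $\gamma$ would meet the opposite meridian once by Lemma 2.3, and $Q$ would be weakly reducible.

The curve $c$ is homologous to an even multiple of the meridian of $K$. It is also the $p$-th power of the core of $U$, which generates $\pi_1(Y)$. By Lemma 2.7, $Y-K$ is irreducible, so its fundamental group is torsion-free. Therefore
$$c\text{ is neither null-homotopic nor homotopic to a meridian in }Y-K.\tag{2}$$

*Step 1. Each copy of $c$ in $P\cap Q$ is long in $P$ and misses a shadow of $P$.*

Choose $\partial U$ transverse to $P$ and equal to $Q$ near the given copy. By (2), the curves of $P\cap\partial U$ essential in $\partial U$ are essential in $P$ and are not disk curves.

Suppose a curve trivial in $\partial U$ is essential in $P$. Lemma 2.4 gives an unpunctured compressing disk for $P$ whose boundary misses $c$. This boundary is round, since $c$ is not a disk curve. The claim follows in this case.

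Otherwise remove the trivial curves. By Lemma 2.2, the remaining curves are all parallel in $P$. So $P\cap U$ consists of annuli, as in Lemma 4.2. They cut $U$ into solid tori, and $c$ winds $p$ times around one of them. Shrink that one until it meets $P$ in a single annulus. Its frontier is cabled, and the claim follows from Lemma 2.2.

*Step 2. The curve $c$ misses a cut curve $\gamma'$ of $P$.*

The number of copies of $c$ is odd, while the number of curves of $P\cap Q$ long in $P$ is even. So some other curve $\gamma'$ of $P\cap Q$ is long in $P$. It bounds a c-disk missing $c$, lying in $Q$ or in a side of $Q$. By (2), $\{c,\gamma'\}$ is a pants decomposition of $P$. Lemma 2.4 and (2) show that $\gamma'$ is a disk curve of $P$. It is a cut curve, since $c$ is not a disk curve.

Say $c$ misses a shadow of $A$. Since $c\ne\alpha$, its slope is not $\sigma$. So $\gamma'$ is a cut curve of $B$, and $c$ winds $p$ times around $A$. Let $U'\subset A$ be cut off by a cabled annulus and meet $P$ in a neighborhood of $c$.

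*Step 3. The solid tori $U$ and $U'$ are isotopic in $Y-K$.*

Their boundaries cross along $c$. By (2) and irreducibility, we can remove all trivial curves of intersection. Then $\partial U'$ cuts $U$ into solid tori, one of which, $U_0$, is isotopic to $U$.

If $U_0\subset Y-U'$, then $p$ times its core vanishes in $H_1(Y-U')=\mathbb Z$. This is impossible, because its core generates $H_1(Y)$. So $U_0\subset U'$. It is cut out by annuli, and $c$ winds $p$ times around both solid tori, so it is isotopic to $U'$. We now assume $U=U'$.

*Step 4. Conclusion.*

Every twice-punctured meridian disk $\Delta'$ of $W$ is isotopic to $\Delta$. If the disks are disjoint, they are parallel by (R2). In general, make their boundaries disjoint and replace a subdisk of $\Delta$ by an innermost subdisk of $\Delta'$. By (2), the two subdisks have equally many punctures. The new disk can be pushed off $\Delta$ and has fewer intersections with $\Delta'$, so induction applies.

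Let $\mathcal T'$ be the union of $A-U$ and a neighborhood of the punctured disk bounded by $\gamma'$. It lies between two twice-punctured meridian disks of $W$, so it is a product or a copy of $\mathcal R$. In either case its string $K\cap A$ is unknotted.

The exterior of this string is the exterior of the knot in $S^3$ whose diagram consists of the meridian of $A-U$ and $\gamma'$. By Lemma 2.5, these curves meet once. Lemma 2.3 now shows that $\mathcal T'$ is a product. So $P$ is isotopic to $\partial\mathcal R$ tubed along a string of $\Delta\times I$, and Lemma 3.2 applies. ∎

**Theorem 5.4.** *If $Q$ is strongly irreducible, then every splitting torus $P$ for $K$ is adjacent to $Q$.*

*Proof.* Cases (i) and (ii) of Lemma 5.1 follow from Proposition 4.1 and Lemmas 5.2 and 5.3. In case (iii), all splitting tori of a torus knot are equivalent, by Morimoto [13, Theorem 3]; see also [12, Section 1].

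In case (iv), $Y=S^3$. The two disk curves miss an arc $e$ from $z$ to $w$. They are cut curves by strong irreducibility, so $Q$ gives a decomposition (1). Since they meet once, $\mathcal T$ is rational and $\partial F$ is the commutator of the meridians of its strings. So the fraction of $\mathcal T$ relative to $\partial F$ has denominator $2$.

The fractions $r_\alpha,r_\beta$ of the other two tangles have odd denominators, since $\alpha$ and $\beta$ are long. Neither is an integer. For instance, if $r_\alpha$ were, then $\alpha$ would meet $\tau_e$ once, and $Q$ would be weakly reducible. Thus $K$ is the Montesinos knot $M(1/2,r_\alpha,r_\beta)$.

Its double branched cover has a unique Seifert fibration, with three exceptional fibers. So $K$ determines $(r_\alpha,r_\beta)$ up to interchange and the changes $(r_\alpha+k,r_\beta-k)$ with $k\in\mathbb Z$. The pair determines the diagram. The two ambiguities are realized by isomorphisms, namely the reflection swapping $\sigma_e$ and $\tau_e$ and the half-twists about $e$.

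Since $K$ is neither trivial nor 2-bridge, $P$ is strongly irreducible by Lemma 2.6. Apply Lemma 5.1 with the roles of the tori reversed. The first three cases give the conclusion as before. In the fourth, the diagrams are isomorphic by the preceding paragraph. ∎

*Proof of Theorem 1.1.* The moves preserve knots by Proposition 3.1. Conversely, let $P$ and $Q$ be splitting tori for one knot $K$. If either is strongly irreducible, apply Theorem 5.4 and Proposition 3.3. If either has a simple diagram, apply Lemma 2.5.

Otherwise their diagrams are those of $C(p,q_i,1,u_i,v_i)$ with $u_i>1$, by Lemma 2.6. For $p>1$, the JSJ decomposition of the exterior of $K$ has two parts. One is the exterior of $\mathfrak b(u_i,v_i)$. The other is fibered by meridians over an annulus, with one exceptional fiber whose invariant determines $q_i$. Hence $q_1\equiv q_2\pmod p$ and $\mathfrak b(u_1,v_1)\cong\mathfrak b(u_2,v_2)$. For $p=1$ this is immediate. By Schubert's theorem, the diagrams are equal or differ by an inversion. ∎

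## 6. The number of diagrams

Write $T^2=\mathbb R^2/\mathbb Z^2$ with $z=0$. Let $\mathcal X$ be the metric completion of the universal cover of $T^2-\{z\}$, based at $w$. The added points are **vertices**. They are exactly the points that develop into $\mathbb Z^2$. An **edge** is a straight segment joining two vertices and containing no other.

A non-vertex $x\in\mathcal X$ is a homotopy class of paths starting at $w$. Pushing $w$ along such a path gives a diffeomorphism $f_x$ fixing $z$. For $x$ near a vertex, the short segment from $z$ to $f_x(w)$ pulls back to an arc from $z$ to $w$. This identifies vertices with isotopy classes of arcs. Indeed, by the Birman exact sequence the point-pushing group acts transitively on both sets, and both stabilizers are generated by the twist about the round curve.

A **tree** of slope $\lambda$ is a component of the union of the edges of slope $\lambda$. These trees cut $\mathcal X$ into flat strips. Since $\mathcal X$ is simply connected, each complementary component of a tree contains exactly one strip adjacent to it.

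Two arcs span an edge of slope $\lambda$ exactly when they form a simple closed curve of that slope. The arcs missing a given long curve $\gamma$ are connected by such edges [12, Section 2]. So trees correspond to long curves, and the vertices of the tree $T_\gamma$ are the arcs missing $\gamma$.

Disjoint nonparallel long curves can be straightened together, so their trees bound a common strip. For curves of different slopes, $T_\gamma$ meets $T_{\gamma'}$ exactly when $(\gamma,\gamma')$ is simple. To see this, note that both curves are straight at a common point of the trees. Conversely, straighten a simple diagram and place the basepoints at the centers of their parallelograms, or near each other if they share one.

An embedded polygon in $\mathcal X$ bounds a flat disk with no vertex inside, and angles within a tree are multiples of $\pi$. The Gauss–Bonnet formula therefore gives the following facts.

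- Trees contain no cycles, and two distinct trees share at most one point.
- A triangle with sides in three trees is Euclidean, with straight sides.

Assume that $(\alpha,\beta)$ is not simple, so $T_\alpha\cap T_\beta=\emptyset$. For a flip curve $\ell$, the tree $T_\ell$ meets $T_\alpha$ and $T_\beta$ in single vertices $a$ and $b$. Let $a=v_0,\dots,v_k=b$ be the **flip path** joining them in $T_\ell$. Its **word** is $(j_1,\dots,j_{k-1})$, where $j_i\pi$ is the signed angle from $v_iv_{i-1}$ to $v_iv_{i+1}$.

Deck transformations and the lifts of $-1$ act transitively on the oriented edges of a given slope. So the word and the three slopes determine the diagram. The reflection $\rho$ changes the signs of the angles, and so does traversing the path backwards. Hence *a flip reverses the word*. We call the flip **effective** if its word is not a palindrome. Only effective flips can change the diagram, and they have $k\ge3$.

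**Lemma 6.1.** *There is at most one effective flip with $n_A\ge2$, and at most one with $n_B\ge2$.*

*Proof.* Suppose $[a,b]$ and $[a',b']$ are distinct effective flip paths, both with $n_A\ge2$.

First suppose that they meet at a point $x$, and that $v_1\in[a,x]$. The lattice triangle $aa'v_1$ lies in the Euclidean triangle $aa'x$, so it has no interior lattice point. If its side $a'v_1$ is an edge, Pick's formula gives $n_A=1$. This side is an edge when $v_1\ne x$, so $v_1=x$. By symmetry $v_1'=x$, and then $a'v_1$ is an edge after all. This contradiction shows that $x\in[a,v_1)$. So $v_1,\dots,v_{k-1}$ lie inside a side of the Euclidean triangle $xbb'$. The word is then constant, a contradiction.

Now suppose that the paths are disjoint. Triangulate the quadrilateral $abb'a'$ by diagonals, using all vertices on its boundary. Every triangle has area $1/2$. So the tip of an ear is a corner at which the two slopes have intersection number one, and can only be $b$ or $b'$.

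The dual tree is therefore a path, and every diagonal separates $b$ from $b'$. Thus the triangle on any edge of $[a,b]$ has its third vertex in $(b,b')$. These triangles lie in strips adjacent to $T_\ell$, and all lie in one complementary component of $T_\ell$. So they lie in a single strip, and the word is again constant.

The statement for $n_B$ is symmetric. ∎

**Lemma 6.2.** *At most one cut curve $\gamma$ of $B$ makes $(\alpha,\gamma)$ simple. If there is one, then no effective flip has $n_B\ge2$.*

*Proof.* The tree $T_\gamma$ meets $T_\alpha$ and cobounds a strip with $T_\beta$. This strip lies in the complementary component of $T_\beta$ containing $T_\alpha$, so it is unique.

If $n_B\ge2$, the last edge of the flip path crosses this strip and meets $T_\gamma$ at an interior point $x$ of that edge. Then $[a,x]$ is a side of a Euclidean triangle whose other sides lie in $T_\alpha$ and $T_\gamma$. So the word is constant. ∎

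*Proof of Theorem 1.2.* A knot with a simple diagram has one diagram. A knot with only weakly reducible splitting tori has at most two, by the proof of Theorem 1.1. Otherwise fix a strongly irreducible torus $P$ with a non-simple diagram. By Theorem 5.4, every other diagram comes from an effective flip with $n_A\ge2$ or $n_B\ge2$, or from a torus $P[\gamma]$.

By Proposition 3.3 and Lemmas 6.1 and 6.2, the flips with $n_B\ge2$ and the cut curves of $B$ together give at most one new diagram. The same holds for $A$. So there are at most three diagrams.

For sharpness, fix $j\ge3$ and a vertex $x$. In the sector of angles $[0,\pi/2]$ at $x$, place a right triangle with horizontal leg $1$ and vertical leg $m$. In the sector $[j\pi,j\pi+\pi/2]$, place one with horizontal leg $n$ and vertical leg $1$. Neither has interior lattice points, so both lie in $\mathcal X$. Let $T_\alpha$ and $T_\beta$ be the trees containing their hypotenuses. The slopes are
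$$\sigma=(1,-m),\qquad\tau=(n,-1),$$
so this defines a diagram $D_0$ of a knot in $L(mn-1,n)$, after a reflection if necessary.

The horizontal legs form a flip path with $(n_A,n_B)=(m,1)$. The vertical legs form one with $(n_A,n_B)=(1,n)$. Each has angle $j\pi$ at $x$ and angle $\pi$ at its other interior vertices. Let $D_1$ and $D_2$ be the two flipped diagrams.

By Gauss–Bonnet, no side of an embedded triangle or quadrilateral made of trees contains an angle of at least $3\pi$. So these diagrams are not simple, and a vertex at which one flip path has such an angle lies on every flip path. Distinct flip paths share at most one point. Hence each $D_i$ has exactly one such vertex.

Count the strips of slope $\sigma$ separating this vertex from $T_\alpha$, and the strips of slope $\tau$ separating it from $T_\beta$. For $D_0,D_1,D_2$ the counts are
$$(m,n),\qquad(mn,1),\qquad(1,mn).$$
So the only possible isomorphism is one from $D_1$ to $D_2$ that swaps the sides. Up to sign, it would act on $\mathbb Z^2$ by swapping $\sigma$ and $\tau$. It would send $(1,0)$ to $(m-n,\,1-m^2)/(mn-1)$, which is not integral. Thus the three diagrams are distinct. Different values of $j$ give different diagrams, and hence infinitely many knots. ∎

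**Remark 6.3.** For an effective flip the arcs $a$ and $b$ cross. So each of the $n_A$ arcs of $\alpha-\ell$ meets each of the $n_B$ arcs of $\beta-\ell$, and $n_An_B\le|\alpha\cap\beta|$. Applying Theorem 1.1 to a given diagram therefore requires checking only finitely many curves $\ell$.

## 7. Hyperbolic constrained knots

*Proof of Theorem 1.3.* After taking a mirror image, assume $u>2v\ge4$. By [17, Lemma 4.2], $\widehat{HFK}$ has rank $u$ in some spin$^c$ structures and rank $u-2v$ in others. For the diagrams in Lemma 2.6, the rank is the same in all spin$^c$ structures. So the standard splitting torus is strongly irreducible, and the knot exterior is irreducible by Lemma 2.7.

The exterior is not Seifert fibered, since that would force $v=\pm1$ [17, Theorem 1.11]. By Thurston's hyperbolization theorem and Lemma 2.7, it remains to exclude a flip curve $\ell$ with $n_A,n_B\ge2$.

Put $\alpha,\beta,\ell$ pairwise in minimal position. Since $\ell$ and $\alpha$ miss a common shadow, all their crossings have the same sign. The same holds for $\ell$ and $\beta$. Moreover $\ell\cup\beta$ cuts $T^2$ into $n_B$ parallelograms, one of which contains both basepoints.

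The standard diagram has $v\ge2$ nested rainbows around $z$, that is, arcs of $\beta-\alpha$ cutting off bigons that contain $z$. The two innermost rainbows $r_1,r_2$ are oppositely oriented [17, Proposition 3.6]. By the sign conditions, every arc of $\ell$ in the bigon of $r_2$ runs from $\alpha$ to $r_2$ and does not cross $r_1$. So $\ell$ misses the bigon of $r_1$, and some arc $\delta$ crosses the rectangle from $r_1$ to $r_2$ without meeting $\ell$.

The inner side of $r_1$ lies in the parallelogram containing the basepoints. Since $n_B\ge2$, the arc $\delta$ lies in a different, unpunctured parallelogram. Both its ends meet $\beta$ from the same side, so it is parallel into $\beta$. Hence so is a side of the rectangle lying in $\alpha$. This contradicts the minimal position of $\alpha$ and $\beta$. ∎

## References

1. J. Berge and M. Scharlemann, *Multiple genus 2 Heegaard splittings: a missed case*, Algebr. Geom. Topol. 11 (2011).
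2. F. Bonahon and J.-P. Otal, *Scindements de Heegaard des espaces lenticulaires*, Ann. Sci. École Norm. Sup. 16 (1983).
3. C. Chang and X. Yang, *On Heegaard diagrams of (1,1) knots*, arXiv:2612.36390.
4. J. Frías, *On a parameterization of (1,1)-knots*, arXiv:2108.04404.
5. H. Goda and C. Hayashi, *Genus two Heegaard splittings of exteriors of 1-genus 1-bridge knots*, arXiv:1009.2134.
6. H. Goda, H. Matsuda and T. Morifuji, *Knot Floer homology of (1,1)-knots*, Geom. Dedicata 112 (2005).
7. A. Hatcher and W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980).
8. C. Hayashi, *Satellite knots in 1-genus 1-bridge positions*, Osaka J. Math. 36 (1999).
9. C. Hayashi, *1-genus 1-bridge splittings for knots*, Osaka J. Math. 41 (2004).
10. A. Kent, C. Leininger and S. Schleimer, *Trees and mapping class groups*, J. Reine Angew. Math. 637 (2009).
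11. T. Kobayashi and O. Saeki, *The Rubinstein–Scharlemann graphic of a 3-manifold as the discriminant set of a stable map*, Pacific J. Math. 195 (2000).
12. Y. Koda and Y. Tanaka, *The Goeritz groups of (1,1)-decompositions*, arXiv:2403.15809.
13. K. Morimoto, *On minimum genus Heegaard splittings of some orientable closed 3-manifolds*, Tokyo J. Math. 12 (1989).
14. H. Rubinstein and M. Scharlemann, *Genus two Heegaard splittings of orientable three-manifolds*, Geom. Topol. Monogr. 2 (1999).
15. H. Schubert, *Knoten mit zwei Brücken*, Math. Z. 65 (1956).
16. M. Tomova, *Multiple bridge surfaces restrict knot distance*, Algebr. Geom. Topol. 7 (2007).
17. F. Ye, *Constrained knots in lens spaces*, Algebr. Geom. Topol. 23 (2023); arXiv:2007.04237.
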